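\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{titlesec}
\usepackage{hyperref}
\titleformat{\subsubsection}[runin]{\normalfont\bfseries}{\thesubsubsection}{0.5em}{}[]

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\En}{En}
\newcommand{\Sy}{\mathrm{S}}
\newcommand{\cO}{\mathcal{O}}
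\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\OI}{\mathbf{O}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\Cc}{C_c^\infty}
\newcommand{\match}{\leftrightarrow}

\title{Relative Fundamental Lemmas for Centers of Parahoric Hecke Algebras in
Every Characteristic: the Jacquet--Rallis Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an explicit Jacquet--Rallis transfer of every central element in the
Hecke algebra of every parahoric subgroup of a unitary group attached to an
unramified quadratic extension. The local field is arbitrary. At hyperspecial
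level we obtain the homogeneous spherical fundamental lemma, also in
characteristic two. The proof is local. It includes a fundamental lemma for all
class functions of depth zero, in which the transfer is Ennola duality.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Jacquet--Rallis fundamental lemmas for parahoric Hecke algebras}

Let $E/F$ be an unramified quadratic extension of non-archimedean local fields,
and let $V$ be a Hermitian space of dimension $n$ with a vector $e'$ of norm
one. The approach of Jacquet and Rallis \cite{JR11} to the Gan--Gross--Prasad
conjecture compares orbital integrals for $H'=\U(e'^\perp)$ acting on $\U(V)$
with those for $H=\GL_{n-1}(F)$ acting on
$\Sy_n=\{\gamma\in\GL_n(E):\gamma\bar\gamma=1\}$.

The fundamental lemma for the unit element is due to Yun \cite{Yu11} in
characteristic larger than $n$, and to Beuzart-Plessis \cite{BP21} in
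characteristic zero. Leslie \cite{Les23} extended it to the spherical Hecke
algebra of $\U_{n-1}\times\U_n$ over $p$-adic fields; this is the homogeneous
version. Wang and Zhang \cite{WZ24} proved the inhomogeneous version, for the
spherical Hecke algebra of $\U_n$, in characteristic larger than $2n$. Beyond
hyperspecial level, Z.~Zhang \cite{ZZ25} found transfers of characteristic
functions of maximal parahoric subgroups; see also \cite{LRZ24b}. Li, Rapoport
and Zhang \cite[\S1]{LRZ24} explain the interest of the Iwahori level and note
the lack of candidates for the transfer there.

We remove the condition on the characteristic and allow any parahoric subgroup.
As in Haines's base change fundamental lemma \cite{Ha09}, the center of the
parahoric Hecke algebra takes the place of the spherical Hecke algebra. Let
$\cZ_n$ be the center of the Iwahori--Hecke algebra of $\GL_n(E)$.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
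Let $F$ be any non-archimedean local field and $P\subset\U(V)$ any parahoric
subgroup. Put $f'_P=\vol(P\cap H')^{-1}\One_P$, and let $f_P$ be the explicit
function \eqref{eq:fP} on $\Sy_n$. For every $\zeta\in\cZ_n$ and every regular
semisimple $\gamma\in\Sy_n$,
\[
\omega(\gamma)\int_H(\zeta f_P)(h\gamma h^{-1})\,\eta(\det h)\,dh
=\int_{H'}\bigl(\BC(\zeta)f'_P\bigr)(h\gamma'h^{-1})\,dh
\]
if $\gamma$ matches $\gamma'\in\U(V)$, and the left side is zero if there is no
such $\gamma'$. If $e'$ lies in all vertex lattices fixed by $P$, the
homogeneous version of this identity holds for all of $\cZ_{n-1}\otimes\cZ_n$.
\end{theorem}

Here $\omega$ is the transfer factor and $\BC$ is base change. The functions
$\BC(\zeta)f'_P$ exhaust the center of the Hecke algebra of $P$. The group
$\U(V)$ need not be quasi-split.

The transfer is simplest in the case of the last sentence of the theorem. Let
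$P$ have reductive quotient $\prod_j\GL_{r_j}(k_E)\times\U_{b_0}(k)\times\U_a(k)$,
with $e'$ belonging to the last factor. Then
\begin{equation}\label{eq:standard}
f_P=\sum_{0\le i_j\le 2r_j}
\frac{(-1)^{i_1+\dots+i_s}}{\vol(K_{\mathbf i}\cap H)}\,
\One_{\Sy_n\cap K_{\mathbf i}},
\end{equation}
where $K_{\mathbf i}\subset\GL_n(\cO_E)$ consists of the matrices that are block
upper triangular modulo $\pi$, with blocks of sizes
$(i_1,2r_1-i_1,\dots,i_s,2r_s-i_s,b_0,a)$. The case $a=n$ gives the following.

\begin{corollary}[\S\ref{ss:spherical}]\label{cor:spherical}
The homogeneous Jacquet--Rallis fundamental lemma holds for the full spherical
Hecke algebra over every non-archimedean local field.
\end{corollary}

The case $\zeta=1$ of Theorem \ref{thm:intro} comes from a more general result.

\begin{theorem}[Theorem \ref{thm:depth0}]
Let $\Lambda\ni e'$ be a vertex lattice. Every class function on the reductive
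quotient of its stabilizer, inflated and extended by zero, has an explicit
transfer to $\Sy_n$. It is obtained by expanding the function in Green
polynomials and replacing $-q$ by $q$.
\end{theorem}

\subsubsection{Scope and related work.}
Bartling and Ito \cite{BI26} observe that their method of close fields carries
the group version of the Jacquet--Rallis fundamental lemma to positive
characteristic. In characteristic zero, the compatibility of transfer with
central elements, which is one of our two steps, can also be deduced from the
spectral characterization of transfer in \cite{BPLZZ21}. Our argument does not
use that characterization or the existence of smooth transfer. We do not obtain
transfers of general non-central elements of the Iwahori--Hecke algebra, and we
do not treat ramified $E/F$.

\subsection{Sketch of the proof}

\subsubsection{}
The basic tool is that transfer on the Lie algebra commutes with partial Fourier
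transforms. This is W.~Zhang's theorem \cite{Zh14} in characteristic zero. We
give a version of his induction that works in every characteristic.

\subsubsection{}
Beuzart-Plessis's argument with the Weil representation \cite{BP21}, extended to
vertex lattices as in \cite{ZZ25}, matches the constant functions of depth zero.
We refine this matching by the residual characteristic polynomials and apply one
Fourier transform. Springer's formula and a triangularity argument then isolate
each Green function, however small the residue field is. Fourier transforms play
a similar role in the work of Waldspurger and of Kazhdan--Varshavsky on
endoscopy; see \cite{KV12}.

\subsubsection{}
For the center we use the operator with kernel $|\det(\gamma-\gamma_1)|^s$. In a
Cayley chart it is a Fourier multiplier, so it preserves transfer. Spectrally it
is the Godement--Jacquet gamma factor on $\Sy_n$ and the doubling gamma factor on
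$\U(V)$, and the Laurent coefficients of these factors generate the centers. Mao
and Wan \cite{MW26a,MW26b} have used operators that act by gamma factors to
prove other spherical fundamental lemmas.

\subsection{Structure of the paper}

The precise statements are in \S\ref{s:local}. Fourier transforms are treated in
\S\ref{s:fourier}, functions of depth zero in \S\ref{s:depth0}, and central
elements in \S\ref{s:center}. We combine these in \S\ref{s:proof}.
Appendix~\ref{s:app} contains three auxiliary results that do not involve orbital
integrals.

\subsection{Notations}

\begin{itemize}
\item $\cO$, $\pi$, $k$, $q$: the integers, a uniformizer, the residue field of
$F$ and its order; $\cO_E$, $k_E$: the same for $E$; $E^1$: the elements of norm
one;
\item $\eta(x)=(-1)^{\val x}$ for $x\in E^\times$; $\psi$: a character of $F$ of
conductor $\cO$. Fourier transforms use self-dual measures;
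\item $\theta\in\cO_E$: an element such that $\delta=\theta-\bar\theta$ is a unit;
\item $(\ ,\ )$: the form on $V$, linear in the first variable;
$v^*=(\,\cdot\,,v)$; $V^\flat=e'^\perp$; $\sgn V$: the value of $\eta$ on a Gram
determinant;
\item $\fs=\mathfrak{gl}_n(F)$; $\fs'$: the self-adjoint operators on $V$;
\item $e$, $e^\vee$: the last standard basis vector of $F^n$ and the last
coordinate function.
\end{itemize}

\section{Local Formulations}\label{s:local}

\subsection{Matching orbits}

\subsubsection{}
Consider triples $(\gamma,u,u^\vee)$ of an operator, a vector and a co-vector on
an $n$-dimensional $E$-space. A triple is \emph{regular semisimple} if
$\det(u^\vee\gamma^{i+j}u)_{0\le i,j<n}\neq0$. Equivalently, the rational
function $u^\vee(T-\gamma)^{-1}u$ has degree $n$. This function then carries the
same information as the \emph{invariants}: the characteristic polynomial of
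$\gamma$ and the numbers $u^\vee\gamma^iu$, $0\le i<n$. The basis $(\gamma^iu)$
shows that regular semisimple triples form a $\GL_n$-torsor over an open subset
of the affine space of invariants.

On the symmetric side we take triples in $\Sy_n\times F^n\times(F^n)^\vee$, and
on the unitary side triples $(\gamma,v,v^*)$ with $\gamma\in\U(V)$. In both cases
the conjugates of the invariants are the invariants of $(\gamma^{-1},u,u^\vee)$.
So the two regular semisimple loci are torsors, under $\GL_n$ and $\U(V)$, over
one smooth geometrically irreducible $F$-variety $\mathfrak C$. A point of
$\mathfrak C(F)$ has one orbit above it on the symmetric side and at most one on
the unitary side. The same holds in the \emph{Lie algebra case}, where $\fs,\fs'$
replace $\Sy_n,\U(V)$ and the invariants lie in $F$.

\subsubsection{}
Put $\omega(\gamma,u)=\eta(\det(u,\gamma u,\dots,\gamma^{n-1}u))$. For test
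functions on triples define
\[
\OI(\Phi)(x)=\int_{\GL_n(F)}(\omega\Phi)(hx)\,dh,\qquad
\OI'(\Phi')(x')=\int_{\U(V)}\Phi'(hx')\,dh .
\]
We view these as functions on $\mathfrak C(F)$, extending the second by zero.
They are locally constant, because torsors under smooth groups are locally
constant families in the analytic topology. We write $\Phi\match\Phi'$, and say
that the functions \emph{match}, if $\OI(\Phi)=\OI'(\Phi')$. It is enough to check
this on a dense Zariski open subset. Matching is preserved when both functions
are multiplied by a locally constant function of the invariants.

For test functions $f,f'$ of $\gamma$ alone, we define $f\match f'$ in the same
way, using the triples $(\gamma,e,e^\vee)$ and $(\gamma',e',e'^*)$ and
integrating over $H$ and $H'$. This is the relation in Theorem \ref{thm:intro},
with $\omega(\gamma)=\omega(\gamma,e)$. Fixed vectors with $u^\vee u=t\neq0$ are
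reduced to this case by dividing $u^\vee$ and the Hermitian form by $t$. This
preserves $\U(V)$ and $\fs'$, and multiplies $\sgn V$ by $\eta(t)^n$. A space
with no vector of norm one has dimension one; for it, $f\match f'$ means $f=0$.

\subsubsection{Slices.}\label{sss:slice}
Let a unimodular group $G$ act on $Z\times Y$, and let $z_0\in Z$ have closed
orbit and unimodular stabilizer $G_0$. Given $\Phi\in\Cc(Z\times Y)$, choose
$\beta\in\Cc(G)$ with $\int_{G_0}\beta(hs)\,ds=1$ whenever
$\Phi(hz_0,\cdot)\ne0$. The \emph{slice} of $\Phi$ at $z_0$ is
\[
\Phi_0(y)=\int_G\beta(h)\,\eta(\det h)\,\Phi(hz_0,hy)\,dh ,
\]
where $\eta\circ\det$ is trivial on the unitary side. By Fubini's theorem, the
$\eta$-twisted $G$-orbital integral of $\Phi$ at $(z_0,y)$ is the
$\eta$-twisted $G_0$-orbital integral of $\Phi_0$ at $y$. The slice is a finite
linear combination of translates of the functions $\Phi(z,\cdot)$. Slicing
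therefore commutes with $G$-equivariant operators in the variable $y$.

\subsection{Local transfer maps}

\subsubsection{Central elements.}
The \emph{Iwahori part} of a smooth representation is the subrepresentation
generated by its Iwahori-fixed vectors. The Bernstein center
$\cZ_n=\mathbb C[\alpha_1^{\pm1},\dots,\alpha_n^{\pm1}]^{\mathfrak S_n}$ acts on
Iwahori parts for $\GL_n(E)$. An element $\zeta$ acts by $\zeta(\alpha)$ on the
normalized principal series with Satake parameter $\alpha$.

If $V$ has Witt index $d$, the corresponding ring $\cZ(V)$ consists of the
Weyl-invariant Laurent polynomials in $\beta_1,\dots,\beta_d$. These are the
values at $\pi$ of an unramified character of the minimal Levi subgroup
$(E^\times)^d\times\U(V_{\rm an})$. For each parahoric $P$, the map
$\zeta'\mapsto\zeta'\One_P$ identifies $\cZ(V)$ with the center of the Hecke
algebra of $P$; see \cite[\S3]{Ha09}.

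Let $\beta$ be the multiset formed by the $\beta_i^{\pm1}$, together with $1$ if
$n-2d=1$, and with $q,q^{-1}$ if $n-2d=2$. Define $\beta^\flat$ similarly for
$V^\flat$. Base change gives surjections $\cZ_n\to\cZ(V)$ and
$\cZ_{n-1}\to\cZ(V^\flat)$:
\[
\BC(\zeta)=\zeta\bigl((-1)^{n-1}\beta\bigr),\qquad
\BC^\flat(\zeta^\flat)=\zeta^\flat\bigl((-1)^{n-1}\beta^\flat\b igr).
\]
The sign is the usual twist by $\eta^{n-1}$ in the passage from $\GL_n(E)$ to
$\Sy_n$. We let $\GL_n(E)$ and its subgroup $\GL_{n-1}(E)$ act on $\Cc(\Sy_n)$
through $h\cdot\gamma=h\gamma\bar h^{-1}$. We let $\U(V)$ and $H'$ act on
$\Cc(\U(V))$ by left translation.

\subsubsection{Functions of depth zero.}
A \emph{vertex lattice} of type $(a,b)$ is an $\cO_E$-lattice $\Lambda\subset V$
whose dual $\Lambda^\sharp$ satisfies
\[
\Lambda\subset\Lambda^\sharp\subset\pi^{-1}\Lambda,\qquad
\dim\Lambda/\pi\Lambda^\sharp=a,\qquad\dim\Lambda^\sharp/\Lambda=b .
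\]
For $a+b=n$ such lattices exist exactly when $\sgn V=(-1)^b$, and they form one
orbit. The stabilizer maps onto $\U_a(k)\times\U_b(k)$. A \emph{lattice pair} of
type $(a,b)$ is a pair of $\cO$-lattices $L\subset L^\sharp\subset\pi^{-1}L$ in
$F^n$ with the same dimensions. An element of $\Sy_n$ \emph{preserves} an
$\cO$-lattice if it preserves its $\cO_E$-span.

Let $\fo$ run over the orbits of $t\mapsto t^{-q}$ on $\bar k^\times$, or, in the
Lie algebra case, of $t\mapsto t^q$ on $\bar k$. Put $d_\fo=\#\fo$. An element of
$\Sy_a(k)$ or $\U_a(k)$, or of their Lie algebra analogues, has a \emph{Jordan
type} $\lambda=(\lambda_\fo)$. Here $\lambda_\fo$ is the partition formed by its
Jordan blocks at any eigenvalue in $\fo$, and $\sum d_\fo|\lambda_\fo|=a$. Jordan
types classify the conjugacy classes of $\U_a(k)$.

The Green polynomials $Q_\mu^\lambda$ (see \S\ref{ss:green}) give two bases of
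the space of functions of Jordan types:
\[
Q^\pm_\mu(\lambda)=\prod_\fo Q_{\mu_\fo}^{\lambda_\fo}\bigl((\pm q)^{d_\fo}\bigr),
\]
where a factor is zero unless $|\mu_\fo|=|\lambda_\fo|$. The \emph{Ennola map}
$\En$ is the linear bijection $Q^+_\mu\mapsto Q^-_\mu$. On functions of pairs of
Jordan types it acts in both variables.

Let $\varphi$ be a function of pairs of Jordan types of sizes $(a,b)$. Fix a
lattice pair of type $(a,b)$ with $L=\cO^n$. Put
\[
\Phi_\varphi(\gamma,u,u^\vee)
=\varphi\bigl(\gamma|_{L/\pi L^\sharp},\gamma|_{L^\sharp/L}\bigr)
\]
if $\gamma$ preserves $L$ and $L^\sharp$, $u\in L$ and
$u^\vee(L^\sharp)\subset\cO$; put $\Phi_\varphi=0$ elsewhere. Define
$\Phi'_\varphi$ in the same way from a vertex lattice $\Lambda$, with the
condition $v\in\Lambda$.

\subsubsection{Parahoric subgroups.}
A \emph{shape} $\tau=(l,a,b,r,r')$ consists of an integer $l$, a type $(a,b)$,
and sequences of positive integers $r,r'$ with sums $|r|\le a/2$ and
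$|r'|\le b/2$.

An element of $\cC'_\tau$ is a vertex lattice $\Lambda\ni e'$ of type $(a,b)$ for
the form $\pi^l(\ ,\ )$, together with isotropic flags in
$\Lambda/\pi\Lambda^\sharp$ and $\Lambda^\sharp/\Lambda$ whose dimensions jump by
$r$ and $r'$.

An element $c$ of $\cC_\tau$ is a lattice pair of type $(a,b)$ with $e\in L$ and
$\pi^le^\vee(L^\sharp)\subset\cO$, together with indexed flags in
$L/\pi L^\sharp$ and $L^\sharp/L$ having jumps
\[
(i_1,2r_1-i_1,i_2,2r_2-i_2,\dots,a-2|r|),\qquad
(i'_1,2r'_1-i'_1,\dots,b-2|r'|)
\]
for some $0\le i_j\le2r_j$ and $0\le i'_j\le 2r'_j$. If $L=g\cO^n$, put
$\sgn c=\eta(\det g)(-1)^{\sum i_j+\sum i'_j}$. Let $K_c\subset\GL_n(E)$ be the
parahoric subgroup preserving $c$, and define
\[
f_\tau=\sum_{c\in H\backslash\cC_\tau}
\frac{\sgn c}{\vol(K_c\cap H)}\,\One_{\Sy_n\cap K_c}.
\]
The sum is finite, since a compact set of pairs with $u^\vee u=1$ meets finitely
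many orbits of an open subgroup of $\GL_n(F)$. The choice of representatives does
not affect orbital integrals.

Now let $P\subset\U(V)$ be a parahoric subgroup, the stabilizer of a self-dual
periodic lattice chain $\cL$. Each $M\in\cL$ is a vertex lattice for
$\pi^l(\ ,\ )$ for some $l$, which we take minimal. The other members of $\cL$
amount to two isotropic flags, so $M$ determines a shape $\tau(M)$. Let $M$ be
the smallest member containing $e'$, and $M^+$ the largest member strictly inside
$M$. Put
\begin{equation}\label{eq:fP}
f_P=f_{\tau(M)}-f_{\tau(M^+)} .
\end{equation}

Call $P$ \emph{standard} if $e'$ lies in all vertex lattices of $\cL$. Then
$\tau(M^+)$ has $l<0$, so $\cC_{\tau(M^+)}$ is empty. For $\tau(M)$ we have $l=0$
and $r=\varnothing$, and all lattices involved split off their intersection with
the line of $e$ or $e'$. This gives \eqref{eq:standard}. It also shows that
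$P\cap H'$ and $K_{\mathbf i}\cap\GL_{n-1}(E)$ are parahoric subgroups.

\subsection{Jacquet--Rallis fundamental lemma}

\begin{theorem}\label{thm:main}
Let $P\subset\U(V)$ be a parahoric subgroup and $f'_P=\vol(P\cap H')^{-1}\One_P$.
\begin{enumerate}
\item For all $\zeta\in\cZ_n$ we have $\zeta f_P\match\BC(\zeta)f'_P$.
\item If $P$ is standard, then
$\zeta^\flat\zeta f_P\match\BC^\flat(\zeta^\flat)\BC(\zeta)f'_P$ for all
$\zeta^\flat\in\cZ_{n-1}$ and $\zeta\in\cZ_n$.
\end{enumerate}
\end{theorem}

Part (2) is the homogeneous identity for the parahoric subgroup
$(P\cap H')\times P$; see \eqref{eq:homog}.

\begin{theorem}\label{thm:depth0}
Give the stabilizers of $(L,L^\sharp)$ in $\GL_n(F)$ and of $\Lambda$ in $\U(V)$
volume one. Then $\Phi_\varphi\match\Phi'_{\En\varphi}$ for every $\varphi$, in
the group case and in the Lie algebra case.
\end{theorem}

Restricted to $u^\vee u=1$, this is the second theorem of the introduction.

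\section{Fourier Transforms}\label{s:fourier}

In this section we work in the Lie algebra case, with arbitrary Haar measures on
the groups.

\subsection{The vector variables}

Let $\cF$ be the Fourier transform in $(u,u^\vee)$, or in $(v,v^*)$, with kernel
$\psi(u_1^\vee u_2+u_2^\vee u_1)$.

\begin{lemma}\label{lem:vector}
If $\Phi\match\Phi'$, then $\cF\Phi\match(\sgn V)\,\cF\Phi'$.
\end{lemma}

\begin{proof}
By density we may fix a separable characteristic polynomial $p$. Put $A=F[T]/(p)$,
$A_E=A\otimes E$, $\eta_A=\eta\circ\Nm_{A/F}$ and
$\varrho=\eta(\operatorname{disc}A/F)$.

The elements of $\fs$ with characteristic polynomial $p$ form one closed class.
A representative identifies $F^n$ and its dual with $A$. The remaining invariant
of $(x,y)\in A^2$ is $xy$, and $\omega$ is a constant sign times $\eta_A(x)$.

The classes in $\fs'$ correspond to the $c\in A^\times/\Nm A_E^\times$ for which
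$(A_E,\Tr_{A_E/E}(cz_1\bar z_2))\cong V$. This condition reads
$\eta_A(c)\varrho=\sgn V$. The invariant of $z\in A_E$ is $cz\bar z$.

Slicing at these classes gives $\phi\in\Cc(A^2)$ and $\phi'_c\in\Cc(A_E)$, and it
commutes with $\cF$. For a quasi-character $\chi$ of $A^\times$ with exponent in
$(0,1)$ on each field factor, put
\[
M(\phi,\chi)=\iint\phi(x,y)\,\eta_A(x)\chi(xy)\,d^\times x\,d^\times y,\qquad
M_c(\phi',\chi)=\int\phi'(z)\,\chi(cz\bar z)\,d^\times z .
\]
These converge absolutely and are the Mellin transforms of the orbital integrals.
After absorbing constants into the slices, matching over $p$ means that
$M(\phi,\chi)=\sum_cM_c(\phi'_c,\chi)$ for all $\chi$. Tate's functional equation
gives
\begin{align*}
M(\cF\phi,\chi^{-1}|\cdot|)&=\gamma(\chi)\gamma(\chi\eta_A)\,M(\phi,\chi\eta_A),\\
M_c(\cF\phi',\chi^{-1}|\cdot|)&=\gamma(\chi\circ\Nm)\,M_c(\phi',\chi),
\end{align*}
where the gamma factors use $\psi$ composed with the trace. By inductivity of
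local constants \cite[\S3]{Ta79},
$\gamma(\chi)\gamma(\chi\eta_A)=\varrho\,\gamma(\chi\circ\Nm)$. Indeed $A_E/A$ is
unramified, so the constant is the value of $\eta_A$ on the different of $A/F$.
Finally $M_c(\phi',\chi\eta_A)=\eta_A(c)M_c(\phi',\chi)$, and
$\varrho\,\eta_A(c)=\sgn V$.
\end{proof}

\subsection{The matrix variable}

Let $\hat f$ be the Fourier transform on $\fs$ or $\fs'$ with kernel
$\psi(\tr XY)$.

\begin{proposition}\label{prop:matrix}
If $f\match f'$, then $\hat f\match(\sgn V)^{n-1}\hat f'$. The same holds for
functions of triples, transformed in the first variable.
\end{proposition}

\begin{proof}
The second assertion follows from the first by slicing at each $(u,u^\vee)$ with
$u^\vee u\ne0$. Rescaling the form does not change $(\sgn V)^{n-1}$, since
$n(n-1)$ is even.

The first assertion is clear for $n=1$. For $n>1$ write
$X=\left(\begin{smallmatrix}X_0&u\\u^\vee&d\end{smallmatrix}\right)$, where
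$u\in V^\flat$ and $u^\vee=u^*$ on the unitary side. Then
\begin{equation}\label{eq:schur}
\bigl(e^\vee(T-X)^{-1}e\bigr)^{-1}=T-d-u^\vee(T-X_0)^{-1}u,\qquad
\omega(X,e)=\omega(X_0,u).
\end{equation}
So $f\match f'$ means that for each $d\in F$ the two functions of
$(X_0,u,u^\vee)$ match. The Fourier transform is the composite of those in $d$,
in $(u,u^\vee)$ and in $X_0$. The first commutes with orbital integration. The
second contributes $\sgn V^\flat=\sgn V$ by Lemma \ref{lem:vector}. The third
contributes $(\sgn V)^{n-2}$ by induction.
\end{proof}

\section{Functions of Depth Zero}\label{s:depth0}

\subsection{Lattice descriptions}

\subsubsection{}
Take a point of $\mathfrak C(F)$ with characteristic polynomial $p$. Let $x$ be
the class of $T$ in $A_E=E[T]/(p)$. Extend conjugation to $A_E$ by
$\bar x=x^{-1}$, or by $\bar x=x$ in the Lie algebra case, and let $A$ be the
fixed algebra. The rule $\ell(x^i)=u^\vee\gamma^iu$ defines a linear form
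$\ell\colon A\to F$. The triple $(x,1,\ell)$ on $A$ represents the symmetric
orbit. The unitary orbit, if there is one, is represented by $(x,1)$ on $A_E$
with the form $\ell(z_1\bar z_2)$.

The orbital integrals of $\Phi_\varphi$ and $\Phi'_{\varphi'}$ vanish unless $p$
is integral. In that case put $R=\cO_E[x]\cap A$, so that
$R\otimes\cO_E=\cO_E[x]$. The two integrals are
\[
\sN(\varphi)=\sum_{(L,L^\sharp)}(-1)^{\operatorname{length}_\cO(L/R)}\,
\varphi(L/\pi L^\sharp,L^\sharp/L),\qquad
\sN'(\varphi')=\sum_\Lambda
\varphi'(\Lambda/\pi\Lambda^\sharp,\Lambda^\sharp/\Lambda).
\]
Here a module stands for the Jordan type of $x$ on it. The first sum is over
$R$-stable lattice pairs of type $(a,b)$ in $A$ with $1\in L$ and
$\ell(L^\sharp)\subset\cO$. The second is over $R$-stable vertex lattices of type
$(a,b)$ in $A_E$ containing $1$. It is empty if $A_E\not\cong V$, which agrees
with our extension by zero.

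\begin{lemma}\label{lem:factor}
Let $\varphi=\prod_\fo\varphi_\fo$ and $\varphi'=\prod_\fo\varphi'_\fo$, where
$\varphi_\fo,\varphi'_\fo$ are functions of pairs of partitions, supported in
fixed sizes $(a_\fo,b_\fo)$. Assume:
\begin{enumerate}
\item if $d_\fo$ is even, then $\varphi_\fo=\varphi'_\fo$;
\item if $d_\fo$ is odd, then $\sN(\varphi_\fo)=\sN'(\varphi'_\fo)$ over the
unramified extension of $F$ of degree $d_\fo$, in the Lie algebra case, whenever
$x$ is topologically nilpotent.
\end{enumerate}
Then $\sN(\varphi)=\sN'(\varphi')$.
\end{lemma}

\begin{proof}
The ring $R$ is a product of local rings, indexed by the $\fo$ that consist of
roots of $p$ modulo $\pi$. Both sums factor accordingly, so we may assume that
$R$ is local, with residue field $k_d$ of degree $d=d_\fo$. Then $R$ contains the
unramified extension $\cO_d$ of $\cO$. Since $(R/\pi)\otimes k_E$ is a quotient
of $k_E[T]$, we have $R/\pi\cong k_d[T]/(T^N)$. Hence $R=\cO_d[X]$ with $X$
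topologically nilpotent. On any $R/\pi$-module, the Jordan type of $X$ over $k_d$
is the partition $\lambda_\fo$ attached to $x$.

Suppose $d$ is odd. Write $\ell$ as the trace of an $\cO_d$-linear form. This
does not change dual lattices, and lengths over $\cO$ and over $\cO_d$ have the
same parity. So (2) applies.

Suppose $d$ is even. All signs are $+1$, and $A_E=A\times A$, with conjugation
exchanging the factors. Let $*$ denote duality with respect to $\ell$. Then
\[
(L,L^\sharp)\longmapsto\Lambda=L\times(L^\sharp)^*,\qquad
\Lambda^\sharp=L^\sharp\times L^*,
\]
is a bijection between the two index sets. It preserves Jordan types, because
finite $k_d[T]/(T^N)$-modules are self-dual. So (1) applies.
\end{proof}

\subsection{Constant functions}

\begin{proposition}\label{prop:unit}
In the Lie algebra case, $\sN(1)=\sN'(1)$ for every type $(a,b)$.
\end{proposition}

\begin{proof}
We follow \cite{BP21,ZZ25}. Let $D_{a,b}(x,\ell)=\sN(1)-\sN'(1)$. We use
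induction on $n$, the case $n=0$ being trivial.

Both sums are empty if $\ell(1)\notin\cO$, or if $\ell(1)$ is a unit and $a=0$.
If $\ell(1)$ is a unit and $a>0$, rescale so that $\ell(1)=1$. Every lattice in
the sums then splits off the integral multiples of $1$. In the notation of
\eqref{eq:schur}, $X$ preserves such a lattice pair exactly when $d\in\cO$ and
$(X_0,u,u^\vee)$ satisfies the support conditions for the complementary pair,
which has type $(a-1,b)$. The same holds for vertex lattices. By induction,
\begin{equation}\label{eq:support}
D_{a,b}(x,\ell)=0\quad\text{unless }\ell(1)\in\pi\cO .
\end{equation}

Let $\SL_2(F)$ act on pairs $(\Phi,\Phi')$ by the Weil representations of the
quadratic forms $u^\vee u$ and $(v,v)$. These are tensor products of the
representations in \cite[Proposition 1.3]{JL70}, which exist in every
characteristic. The upper unipotent element $n(t)$ acts by $\psi(t\,u^\vee u)$,
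and the Weyl element $w$ acts by $(\cF,(\sgn V)\cF)$. By Lemma \ref{lem:vector},
the matching pairs form a subrepresentation. Let $\Xi$ be the class of
$(\Phi_1,\Phi'_1)$ in the quotient. By \eqref{eq:support}, $\Xi$ is fixed by
$n(\pi^{-1}\cO)$.

Up to the common factor $q^{-b}$, the transform $\cF$ changes the conditions on
the vectors to $u\in L^\sharp$, $u^\vee(L)\subset\cO$ and $v\in\Lambda^\sharp$.
The pair $(L^\sharp,\pi^{-1}L)$ has type $(b,a)$, and so does $\Lambda^\sharp$
for the form $\pi(\ ,\ )$. Hence the difference of orbital integrals attached to
$w\Xi$ is $(-q)^{-b}D_{b,a}(x,\pi\ell)$. By \eqref{eq:support}, $w\Xi$ is fixed
by $n(\cO)$.

The groups $n(\pi^{-1}\cO)$ and $w^{-1}n(\cO)w$ generate $\SL_2(F)$. Thus $n(F)$
fixes $\Xi$, and $D_{a,b}$ vanishes where $\ell(1)\ne0$. By density it vanishes
everywhere.
\end{proof}

\subsection{Green functions}

\begin{proof}[Proof of Theorem \ref{thm:depth0}]
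We start in the Lie algebra case. Let $p_1,p_2\in k[T]$ be monic of degrees
$a,b$. Let $\varphi$ be the indicator function of the pairs with characteristic
polynomials $(p_1,p_2)$. Proposition \ref{prop:unit} and Lemma \ref{lem:factor}
give $\Phi_\varphi\match\Phi'_\varphi$.

On either side, let $\fk$ be the lattice of operators preserving the lattice pair
or vertex lattice. Let $\fk^+$ be the kernel of reduction to the two graded
pieces. The duals of $\fk$ and $\fk^+$ under the trace form are $\pi^{-1}\fk^+$
and $\pi^{-1}\fk$. This can be checked after tensoring with $\cO_E$, where $\fk$
becomes a hereditary order. In particular $\vol\fk^+=q^{-(n^2+a^2+b^2)/2}$ on
both sides. The Fourier transform of the inflation of $\varphi$, evaluated at
$\pi^{-1}Y$, is
\[
\One_\fk(Y)\,\vol(\fk^+)\sum_{X\in\fk/\fk^+}\varphi(X)\,\psi(\pi^{-1}\tr XY).
\]

Apply Proposition \ref{prop:matrix}, rescale the operator by $\pi$, and restrict
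to topologically nilpotent $Y$. The last step is multiplication by a function of
the invariants. The first two steps introduce the sign
\[
(-1)^{b(n-1)}(-1)^{\binom n2}=(-1)^{\binom a2+\binom b2}.
\]
This cancels the sign by which the two cases of Lemma \ref{lem:springer} differ.
Hence, for topologically nilpotent $x$,
\[
\sum_{w\in\mathfrak S_a}\sum_{w'\in\mathfrak S_b}
\sgn(w)\sgn(w')\,t_w(p_1)\,t_{w'}(p_2)
\Bigl(\sN\bigl(Q_w(q)\otimes Q_{w'}(q)\bigr)
-\sN'\bigl(Q_w(-q)\otimes Q_{w'}(-q)\bigr)\Bigr)=0 .
\]
Here $Q_w=Q_\mu$ and $t_w=t_\mu$ for $w$ of cycle type $\mu$, and $t_\mu(p)$ is
the number of elements of the $k$-algebra $\prod_i\mathbb F_{q^{\mu_i}}$ with
characteristic polynomial $p$.

For each partition $\mu$, let $p^\mu$ be a product of monic irreducible
polynomials of degrees $\mu_i$, with repetitions allowed. Then
$t_\mu(p^\mu)\neq0$, and $t_\nu(p^\mu)\ne0$ only if $\mu$ refines $\nu$. So the
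matrix $(t_\nu(p^\mu))$ is invertible, and each difference in the sum above is
zero.

This holds for every $F$. Lemma \ref{lem:factor} now applies to
$\varphi=Q^+_\mu\otimes Q^+_\nu$ and $\varphi'=Q^-_\mu\otimes Q^-_\nu$, in the
group case as well.
\end{proof}

\subsection{Counting flags}

\begin{proposition}\label{prop:parahoric}
We have $f_P\match f'_P$ for every parahoric subgroup $P$.
\end{proposition}

\begin{proof}
Take a copy of the ring of symmetric functions for each $\fo$. Send $Q^+_\mu$ on
the symmetric side, and $Q^-_\mu$ on the unitary side, to the product of power
sums $\prod_\fo p_{\mu_\fo}(\fo)$. Then $\En$ becomes the identity. Put
\[
h_\fo(t)=\exp\sum_{i\ge1}\frac{p_i(\fo)\,t^{id_\fo}}{i},\qquad
h(t)=\prod_\fo h_\fo(t)=\sum_ah_at^a .
\]
We use the facts recalled in \S\ref{ss:green}. On both sides, the constant
function in size $a$ is $h_a$.

On the symmetric side, stable subspaces decompose according to $\fo$, and
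parabolic induction is multiplication. So the number of stable flags with jumps
$(n_1,n_2,\dots)$ is $\prod h_{n_j}$.

On the unitary side, consider the operation
$\varphi\mapsto\sum_N\varphi(N^\perp/N)$, where $N$ runs over the stable
isotropic subspaces of dimension $r$. It is multiplication by the coefficient of
$t^{2r}$ in $h(t)h(-t)$. Indeed, for $d_\fo$ odd the $\fo$-component contributes
\[
\exp\sum_i p_{2i}(\fo)t^{2id_\fo}/i=h_\fo(t)h_\fo(-t).
\]
For $d_\fo$ even, that component is the sum of two dual isotropic halves. An
isotropic subspace is then a two-step flag in one half, and the contribution is
$h_\fo(t)^2=h_\fo(t)h_\fo(-t)$.

The number of stable isotropic flags with jumps $r$ is therefore
\[
h_{a-2|r|}\prod_j\sum_{i=0}^{2r_j}(-1)^ih_ih_{2r_j-i}.
\]
This is the Ennola transform of the signed count of flags in the definition of
$\cC_\tau$.

The orbital integral of $f_\tau$ at $\gamma$ is $\omega(\gamma)\sum\sgn c$,
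summed over the $c\in\cC_\tau$ preserved by $\gamma$. For $L=g\cO^n$ we have
$\omega(\gamma)\eta(\det g)=(-1)^{\operatorname{length}(L/R)}$. Apply Theorem
\ref{thm:depth0} with $\ell$ replaced by $\pi^l\ell$. For $\tau=\tau(M)$ or
$\tau(M^+)$, it shows that this integral is the number of elements of $\cC'_\tau$
fixed by $\gamma'$, and that it is zero if there is no $\gamma'$.

Hence the orbital integral of $f_P$ counts the $\gamma'$-stable chains $g\cL$,
$g\in\U(V)/P$, with $e'\in gM\smallsetminus gM^+$. By Lemma \ref{lem:witt}, the
chains with $e'\in gM\smallsetminus gM^+$ form the $H'$-orbit of $\cL$. The count
is therefore the orbital integral of $f'_P$.
\end{proof}

\section{Central Elements}\label{s:center}

\subsection{An integral operator}

\subsubsection{}
Let $(\cX,\mathfrak x,\varepsilon)$ be $(\Sy_n,\fs,1)$ or
$(\U(V),\fs',(-1)^{n-1})$. Let $y,z$ be variables with $yz=\varepsilon q^n$. For
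$\phi\in\Cc(\mathfrak x)$ put $Z(\phi,z)=\int\phi(X)z^{\val\det X}dX$. By Lemma
\ref{lem:fe} this is rational in $z$, and
\begin{equation}\label{eq:fe}
Z(\hat\phi,z)=c(z)\,Z(\phi,y)
\end{equation}
for a nonzero rational function $c$.

\subsubsection{}
For $\xi\in E^1$, the Cayley map $\kappa(X)=\xi(X+\bar\theta)(X+\theta)^{-1}$
identifies $\{\det(X+\theta)\ne0\}\subset\mathfrak x$ with the \emph{chart}
$\{\det(\gamma-\xi)\ne0\}\subset\cX$. It changes invariants in the same way on
both sides. Put $j(X)=\val\det(X+\theta)$. From
$\kappa(X)=\xi-\xi\delta(X+\theta)^{-1}$ we get
\begin{gather*}
\val\det(\kappa(X)-\kappa(Y))=\val\det(X-Y)-j(X)-j(Y),\\
\omega(\kappa(X),u)=(-1)^{(n-1)j(X)}\,\omega(X,u).
\end{gather*}
The invariant volume form of $\GL_n$ pulls back to a constant multiple of
$dX/\det((X+\theta)(X+\bar\theta))^n$. So $d\gamma=q^{2nj(X)}dX$ is an invariant
measure on $\cX$.

\subsubsection{}
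For $f\in\Cc(\cX)$ and $0<|z|<1$ define
\[
\sA(y)f(\gamma)=c(z)^{-1}\int_\cX z^{\val\det(\gamma-\gamma_1)}f(\gamma_1)\,d\gamma_1 .
\]
This operator commutes with the action of $\GL_n(E)$, respectively of
$\U(V)\times\U(V)$. If $f$ is supported in a chart, \eqref{eq:fe} gives, on that
chart,
\begin{equation}\label{eq:chart}
\sA(y)f=(\varepsilon q^{-n}y)^j\cdot
\Bigl(y^{\val\det}\cdot\bigl((\varepsilon q^ny)^jf\bigr)^\wedge\Bigr)^\vee,
\end{equation}
where $\vee$ is the inverse Fourier transform. The charts containing a given
$\gamma$ cover $\cX$. So $\sA(y)f(\gamma)$ is rational in $y$ for all $f$ and
$\gamma$. We write $\sum_iy^i\sA_if(\gamma)$ for its Laurent expansion at $y=0$.

\begin{proposition}\label{prop:Amatch}
Suppose $f\match f'$. If $\sA_if$ and $\sA_if'$ have compact support, they match.
\end{proposition}

\begin{proof}
Choose distinct $\xi_0,\dots,\xi_n\in E^1$. Sort the monic polynomials $p$ of
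degree $n$ by the first index $s$ at which $|p(\xi_s)|$ is maximal. This is a
partition into open sets. It writes $(f,f')$ as a sum of matching pairs, each
supported in one chart.

Take one such pair. By the formula for $\omega$, the functions
$\varepsilon^jf\circ\kappa$ on the two sides match on the Lie algebra. By
Proposition \ref{prop:matrix}, so do the test functions
\[
g_{s,l}=\Bigl(\One_{\val\det=l}\cdot
\bigl(\One_{j=s}\,(\varepsilon q^n)^sf\circ\kappa\bigr)^\wedge\Bigr)^\vee ,
\]
because the signs of the two Fourier transforms cancel. On the set $\{j=j_0\}$,
formula \eqref{eq:chart} expresses $\sA_if$ as the finite sum
$(\varepsilon q^{-n})^{j_0}\sum_{s+l=i-j_0}g_{s,l}$. The factor
$\varepsilon^{j_0}$ converts matching on the Lie algebra back into matching on
$\cX$.

Summing over the charts gives equality of the orbital integrals wherever all
$p(\xi_s)$ are nonzero. This set is dense.
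\end{proof}

\subsection{The spectral description}

Let $e_n=\prod\alpha_i$ and $p_{-i}=\sum_s\alpha_s^{-i}$. Define a Laurent series
over $\cZ_n$ by
\begin{equation}\label{eq:Gamma}
\Gamma(y)=\prod_{i=1}^n\frac{1-\alpha_i/(qy)}{1-y/(q\alpha_i)}
=(-qy)^{-n}e_n\exp\sum_{i\ge1}(q^{-i}-q^i)\,p_{-i}\,\frac{y^i}{i}.
\end{equation}
The scalar matrix $\pi$ acts trivially on $\Sy_n$, hence so does $e_n$. Also
$\BC(e_n)=1$.

\begin{proposition}\label{prop:specS}
On the Iwahori part of $\Cc(\Sy_n)$ we have $\sA(y)=\Gamma(y)$.
\end{proposition}

\begin{proof}
For a function $\phi$ on $\GL_n(E)$ put
$\phi^\natural(g\bar g^{-1})=\int_{\GL_n(F)}\phi(gh)\,dh$. By Hilbert 90 this
maps $\Cc(\GL_n(E))$ equivariantly onto $\Cc(\Sy_n)$. Fix a small $y\ne0$. For
$\phi\in\Cc(\GL_n(E))$ put
\[
\Phi=(q^ny)^{\val\det}\phi,\qquad
\tilde\phi(g)=\hat\Phi(\delta^{-1}g^{-1})\,(q^{-n}y)^{-\val\det g},
\]
where $\hat\Phi$ is the Fourier transform on $\mathrm M_n(E)$ for
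$\psi\circ\Tr_{E/F}$.

We claim that $\sA(y)\phi^\natural=\tilde\phi^\natural$. Both sides are
equivariant in $\phi$, so we may assume that $\phi$ is supported over the chart
$\xi=1$, and compare on that dense chart. For $r,r'\in\mathrm M_n(F)$ write
$\Phi(r,r')=\Phi(r+\bar\theta r')$ and
\[
\Psi(r,r')=\hat\Phi(\delta^{-1}(r+\theta r'))
=\iint\Phi(s,s')\,\psi(\tr(sr'-s'r))\,ds\,ds' .
\]
Their Fourier transforms in the first variable satisfy
$\Psi_1(r,r')=\Phi_1(r',r)$. Taking $g=X+\bar\theta$ and $g=(X+\theta)^{-1}$
respectively, we find
\begin{align*}
(q^ny)^{j}\,\phi^\natural(\kappa(X))&=\int\Phi(Xh,h)\,(q^ny)^{-\val\det h}\,dh,\\
(q^{-n}y)^{-j}\,\tilde\phi^\natural(\kappa(X))&=\int\Psi(hX,h)\,(q^{-n}y)^{\val\det h}\,dh .
\end{align*}
For small $y$ both functions are locally constant and integrable in $X$. Their
Fourier transforms at an invertible $Y$ are
\[
\int\Phi_1(h^{-1}Y,h)\,y^{-\val\det h}\,dh,\qquad
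\int\Phi_1(h,Yh^{-1})\,y^{\val\det h}\,dh .
\]
The substitution $h\mapsto h^{-1}Y$ shows that the second is $y^{\val\det Y}$
times the first. By \eqref{eq:chart} the claim follows.

Now let $\phi$ lie in the Iwahori part, on which the central unit $\delta$ acts
trivially. With $y=q^{2s-1}$, the Godement--Jacquet functional equation
\cite[\S3]{GJ72} says that $\Pi(\tilde\phi)=\gamma(s,\Pi)\,\Pi(\phi)$ for every
irreducible unitary $\Pi$. For a subquotient of an unramified principal series,
$\gamma(s,\Pi)$ is the product of the Tate factors, which is the value of
$\Gamma(y)$. For small $y$, both $\tilde\phi$ and $\Gamma(y)\phi$ lie in $L^1$.
They are therefore equal.
\end{proof}

\begin{proposition}\label{prop:specU}
On the Iwahori part of $\Cc(\U(V))$ we have $\sA(y)=\BC(\Gamma(y))$.
\end{proposition}

\begin{proof}
\emph{Characteristic zero.} We recall the doubling method \cite{LR05}. Let $I(s)$
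be the representation of $\U(V\oplus V^-)$ obtained by normalized induction of
$|\det|_E^s$ from the stabilizer of the diagonal. Sections restrict to functions
on the open orbit $\U(V)$. These functions are integrable for
$\operatorname{Re}s\gg0$, and every $f\in\Cc(\U(V))$ extends by zero to a
section. Let $M^*(s)\colon I(s)\to I(-s)$ be the intertwining operator,
normalized to preserve a fixed nondegenerate Fourier coefficient along the Siegel
unipotent radical. For irreducible $\sigma$, the functional equation is
\[
\sigma\bigl(M^*(s)f\bigr)
=C(s)\,\sigma(-1)\,\gamma(s+\tfrac12,\sigma,\psi)\,\sigma(f),
\]
where $C(s)$ is a nonzero constant times an exponential, independent of $\sigma$.

If $\sigma$ has Iwahori-fixed vectors, then $\sigma(-1)=1$, and
\cite[Theorem 4]{LR05} gives
\[
\gamma(s+\tfrac12,\sigma,\psi)
=\prod_{t\in\beta}\frac{1-tq^{-2s-1}}{1-t^{-1}q^{2s-1}}.
\]
(Multiplicativity reduces this to the trivial representation of the anisotropic
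kernel. For an anisotropic plane, apply the global functional equation of that
theorem to the trivial representation of a unitary group that is quasi-split at
all other finite places.) For $\varepsilon y=q^{2s}$, this product is the value
of $\BC(\Gamma(y))$.

A Cayley chart lies in a big cell $\fs'$ of the Lagrangian Grassmannian. Up to a
factor of the same kind as $C(s)$, the section attached to $f$ is there the
function $(\varepsilon q^ny)^jf\circ\kappa$. The intertwining integral is
convolution with $|\det|_E^{s-n/2}=z^{\val\det}$, and the Fourier coefficients
are the values of the Fourier transform. So \eqref{eq:chart} says that $\sA(y)$
is $M^*(s)$ up to such a factor. Comparing $L^1$-functions for small $y$, as
before, we obtain
\[
\sA(y)=Cy^{\nu}\BC(\Gamma(y))
\]
on the Iwahori part, for some $C\ne0$ and $\nu\in\mathbb Z$.

To determine $C$ and $\nu$, rescale the form so that it represents $1$. Apply
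Proposition \ref{prop:Amatch} to the pair $f_P\match f'_P$, whose orbital
integrals are not all zero. By Proposition \ref{prop:specS} and \eqref{eq:Gamma},
the leading terms on the two sides are $(-qy)^{-n}f_P$ and
$Cy^\nu(-qy)^{-n}f'_P$. Hence $\nu=0$ and $C=1$.

\emph{Positive characteristic.} Choose a monomial Gram matrix for $V$ with
nonzero entries in $\{1,\pi\}$, and the corresponding Iwahori subgroup $I$. By
equivariance it suffices to compare $\sA(y)\One_I$ and $\BC(\Gamma(y))\One_I$ at
representatives $\dot w$ of the affine Weyl group. We take these to be monomial
matrices whose nonzero entries are powers of $\pi$.

The second value is computed in the affine Hecke algebra, so it depends on $F$
only through $q$. The same is true of $c(z)$. The coefficient of $z^i$ in
$c(z)\sA(y)\One_I(\dot w)$ is
\[
\vol\{g\in\dot w^{-1}I:\val\det(1-g)=i\}.
\]
In the chart $\xi=1$ this set is bounded and is defined by congruences, with
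bounds depending only on $n$, $\dot w$ and $i$. So its volume depends only on
$(\cO/\pi^N,\pi)$ for some $N$. That pair also arises from a local field of
characteristic zero. Thus every coefficient has the value found above.
\end{proof}

\begin{theorem}\label{thm:big}
Let $f\match f'$ lie in the Iwahori parts for $\GL_n(E)$ and $\U(V)$. Then
$\zeta f\match\BC(\zeta)f'$ for all $\zeta\in\cZ_n$.
\end{theorem}

\begin{proof}
The $\zeta$ for which this holds for all such pairs form a subalgebra containing
$e_n^{\pm1}$. By Propositions \ref{prop:Amatch}, \ref{prop:specS} and
\ref{prop:specU}, it contains the coefficients of $\Gamma(y)$. By
\eqref{eq:Gamma} it contains all the $p_{-i}$, so it is $\cZ_n$.
\end{proof}

\section{The Proof of the Fundamental Lemma}\label{s:proof}

\subsection{The smaller group}

\subsubsection{}
Let $m=n-1\ge1$. Write $\cX_m\subset\cX_n$ for $\Sy_m\subset\Sy_n$ or
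$H'\subset\U(V)$. Let $G$ be $\GL_m(E)$ in the first case. In the second case let
$G=H'\times H'$, acting by two-sided translation. The \emph{homogeneous} orbital
integral of $\Phi\in\Cc(\cX_m\times\cX_n)$ at $(x,\gamma)$ is
\[
\omega(x^{-1}\gamma)\int_G\Phi(h\cdot x,h\cdot\gamma)\,\eta(\det h)\,dh ,
\]
with $\omega$ and $\eta$ omitted on the unitary side. It is a function of the
invariants of $(x^{-1}\gamma,e,e^\vee)$.

Let $\phi$ and $\phi'$ be test functions on $\GL_m(E)$ and $H'$, and put
$\check\phi(h)=\phi(h^{-1})$. Unfolding at $x=1$ gives
\begin{equation}\label{eq:homog}
\OI(\phi*f)=\OI\bigl((\eta\check\phi)^\natural\otimes f\bigr),\qquad
\OI'(\phi'*f')=\OI'(\check\phi'\otimes f'),
\end{equation}
where $\eta$ stands for $\eta\circ\det$.

\begin{theorem}\label{thm:small}
Let $f\match f'$ lie in the Iwahori parts for $\GL_{n-1}(E)$ and $H'$. Then
$\zeta^\flat f\match\BC^\flat(\zeta^\flat)f'$ for all $\zeta^\flat\in\cZ_{n-1}$.
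\end{theorem}

\begin{proof}
Write $f=\phi*f$ and $f'=\phi'*f'$, with $\phi,\phi'$ in the Iwahori parts of the
two Hecke algebras. By \eqref{eq:homog}, the functions
$\Phi=(\eta\check\phi)^\natural\otimes f$ and $\Phi'=\check\phi'\otimes f'$ match.

Applying $\zeta^\flat$ to $f$ amounts to applying
$\tilde\zeta(\alpha)=\zeta^\flat(-\alpha^{-1})$ in the first variable of $\Phi$.
The multiset $\beta^\flat$ is stable under inversion. So the base change of
$\tilde\zeta$ in rank $m$ is $\BC^\flat(\zeta^\flat)$, and this element commutes
with $\phi'\mapsto\check\phi'$. It remains to show that Theorem \ref{thm:big} in
rank $m$ may be applied in the first variable.

Fix $d\in E$ with $t=1-d\bar d\ne0$. Choose $(u,u^\vee)$ in
$F^m\times(F^m)^\vee$, or of the form $(v,v^*)$ with $v\in V^\flat$, such that
$u^\vee u=t$. Put $k_d=(1+\bar d)/t$ and
\[
\gamma_d=\begin{pmatrix}1-k_d\,uu^\vee&u\\u^\vee&d\end{pmatrix}\in\cX_n .
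\]
The elements $\left(\begin{smallmatrix}B&b\\c&d\end{smallmatrix}\right)$ of
$\cX_n$ with this corner $d$ form the $G$-orbit of $\gamma_d$. Indeed, they
satisfy $\bar cb=t$, respectively $b^*b=cc^*=t$, so $G$ moves $(b,c)$ to
$(u,u^\vee)$. The equations of $\cX_n$ then give $Bu=-\bar du$ and
$u^\vee B=-\bar du^\vee$. The restriction of $B$ to $\ker u^\vee$ can be moved to
$1$ by Hilbert 90, respectively by translation. If there is no $v$, this set is
empty on the unitary side.

This orbit is closed. The stabilizer of $\gamma_d$ is that of $(u,u^\vee)$ in
$H$, or in the diagonal $H'$. With $\rho=u^\vee(Tx-1)^{-1}u$, formula
\eqref{eq:schur} gives
\[
\bigl(e^\vee(T-x^{-1}\gamma_d)^{-1}e\bigr)^{-1}=T-d-\frac{\rho}{1+k_d\rho},\qquad
\omega(x^{-1}\gamma_d)=\omega(x^{-1},x^{-1}u)=\omega(x,u).
\]
For the second formula we use column operations and the fact that $\det x$ is a
unit. Thus $x^{-1}\gamma_d$ is regular semisimple exactly when $(x,u,u^\vee)$ is.
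Their invariants determine each other in the same way on both sides.

Consequently, $\Phi$ and $\Phi'$ match over the locus with corner $d$ if and only
if their slices at $\gamma_d$ match as functions on $\cX_m$. The slices lie in
the Iwahori parts, and slicing commutes with the center. Theorem \ref{thm:big}
therefore gives the required equality wherever $1-d\bar d\ne0$. This set is
dense.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set $\Sy_n\cap K_c$ is stable under $K_c$. So $f_P$ and $f'_P$ lie in the
Iwahori parts, and (1) follows from Proposition \ref{prop:parahoric} and Theorem
\ref{thm:big}.

If $P$ is standard, the terms of $f_P$ are invariant under parahoric subgroups of
$\GL_{n-1}(E)$, and $f'_P$ is invariant under a parahoric subgroup of $H'$. This
remains true after applying $\zeta$ and $\BC(\zeta)$. So (2) follows from (1) and
Theorem \ref{thm:small}.
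\end{proof}

\subsection{The spherical case}\label{ss:spherical}

Let $P$ be the stabilizer of a self-dual lattice containing $e'$, and give the
integral points volume one. Then $f_P=\One_{\Sy_n(\cO)}$ and $f'_P=\One_P$.
Central elements act on these functions as the spherical Hecke operators with the
same Satake transforms. By \eqref{eq:homog}, Theorem \ref{thm:main}(2) is then
Corollary \ref{cor:spherical}. The next lemma, due to Offen \cite{Of04} for
$p$-adic fields, shows that all spherical functions on $\Sy_n$ are covered.

\begin{lemma}
Every $\GL_n(\cO_E)$-invariant element of $\Cc(\Sy_n)$ lies in
$\cZ_n\One_{\Sy_n(\cO)}$.
\end{lemma}

\begin{proof}
Let $\Lambda=\cO_E^n$. For $\gamma\in\Sy_n$ let $\sigma x=\gamma\bar x$. Let $l$
be the least integer such that $s=\pi^l\sigma$ maps $\Lambda$ into itself. If
$l=0$, then $\Lambda$ has a $\sigma$-fixed basis by Galois descent.

If $l>0$, choose $x\in\Lambda$ and a linear form $\chi\colon\Lambda\to\cO_E$ with
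$\chi(sx)$ a unit. Put $\chi'=\overline{\chi\circ s}$. Since $s^2=\pi^{2l}$, the
matrix of $(\chi,\chi')$ on $(x,sx)$ is invertible over $\cO_E$. So
\[
\Lambda=\langle x,sx\rangle\oplus(\ker\chi\cap\ker\chi'),
\]
and both summands span $\sigma$-stable subspaces. By induction, the orbit of
$\gamma$ is determined by the type $\lambda$ of
$\Lambda/(\Lambda\cap\sigma\Lambda)$.

The Hecke operator of a partition $\mu$, applied to $\One_{\Sy_n(\cO)}$, counts
the $\sigma$-stable sublattices of $\Lambda$ with quotient of type $\mu$. This
count is $1$ if $\lambda=\mu$, and it is $0$ unless $\lambda\subset\mu$. The
lemma follows by triangularity.
\end{proof}

\begin{remark}
No other spherical transfer map is possible, because a nonzero spherical function
on $\U(V)$ has a nonzero orbital integral. To see this, take $\lambda$ maximal in
its support and a regular semisimple element close to $\pi^\lambda$. By Mazur's
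inequality, its conjugates lie in double cosets $\ge\lambda$.

For $n=2$, our map sends the characteristic function of the orbit indexed by
$(1,-1)$ to $-\One_{P\pi^{(1,-1)}P}-2\cdot\One_P$. The transfer in \cite{WZ24}
should therefore be read through the Satake functions used in its proof, suitably
signed, and not as a bijection between characteristic functions of Cartan cosets.
The transfer factor there uses $e^\vee$ in place of $e$. It agrees with $\omega$
on all orbits that come from the split space $V$.
\end{remark}

\appendix

\section{Supplement on Hermitian Forms}\label{s:app}

\subsection{Green polynomials}\label{ss:green}

Let $\lambda,\mu$ be partitions of $a$, and let $\mathcal B_\lambda$ be the
Springer fiber of a nilpotent matrix of type $\lambda$. The Green polynomial is
\[
Q_\mu^\lambda(t)=\sum_i\tr\bigl(w,H^{2i}(\mathcal B_\lambda)\bigr)\,t^i ,
\]
where $w$ has cycle type $\mu$ and $H^0$ is the trivial representation. We use
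the following facts.
\begin{itemize}
\item The matrix $(Q^\lambda_\mu(t))$ is invertible for $t\ne0$, and the average
of $Q_w^\lambda$ over $w\in\mathfrak S_a$ is $1$ \cite[III.7]{Mac95}.
\item The values at $q$ and $-q$ are the Green functions of $\GL_a(k)$ and
$\U_a(k)$, in every characteristic \cite{HS77,Ka85}.
\item By transitivity of induction \cite{DL76}, parabolic induction sends
$Q_\mu(q)\otimes Q_\nu(q)$ to $Q_{\mu\cup\nu}(q)$. From
$\GL_r(k_E)\times\U_a(k)$ to $\U_{a+2r}(k)$, it sends
$Q_\mu(q^2)\otimes Q_\nu(-q)$ to $Q_{2\mu\cup\nu}(-q)$.
\end{itemize}
The next lemma is a form of Springer's formula \cite{Sp76}.

\begin{lemma}\label{lem:springer}
Let $\mathfrak y$ be $\mathfrak{gl}_a(k)$, with the sign $+$, or the space of
Hermitian $a\times a$ matrices over $k_E$, with the sign $-$. Let $\psi_0$ be a
nontrivial character of $k$. For monic $p\in k[T]$ of degree $a$ and nilpotent
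$Y\in\mathfrak y$ of type $\lambda$,
\[
\sum_{\substack{X\in\mathfrak y\\ \det(T-X)=p}}\psi_0(\tr XY)
=\frac{(\pm q)^{\binom a2}}{a!}
\sum_{w\in\mathfrak S_a}\sgn(w)\,t_w(p)\,Q_w^\lambda(\pm q).
\]
\end{lemma}

\begin{proof}
Let $\mathfrak g=\mathfrak{gl}_a$ and $\ft=\mathbb A^a$. Let $\cS$ be the direct
image of $\overline{\mathbb Q}_\ell$ under the Grothendieck--Springer map
$\{(X,\mathfrak b):X\in\mathfrak b\}\to\mathfrak g\times\ft$. This map is a small
resolution of $\mathfrak g\times_{\ft/\mathfrak S_a}\ft$, so $\cS$ is a shifted
intersection complex. It is thus $\mathfrak S_a$-equivariant, and it has a
Frobenius structure for either form $\mathfrak y$ of $\mathfrak g$ and the split
form of $\ft$. Twisting by $w$ of type $\mu$ gives a trace function $\cS_w$ on
$\mathfrak y\times\ft_w$, where $\ft_w=\prod\mathbb F_{q^{\mu_i}}$.

Each $\mathfrak b$ is its own annihilator in $\mathfrak g\times\ft$ for the form
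$\tr XY-\tr tt'$, which is nondegenerate in every characteristic. Hence $\cS$ is
its own Fourier transform, with the action of $\mathfrak S_a$ twisted by the sign
character; see \cite{Br86}. So for a constant $C$,
\[
\sum_X\cS_w(X,t)\,\psi_0(\tr XY)
=C\sgn(w)\sum_{t'\in\ft_w}\cS_w(Y,t')\,\psi_0(\tr tt').
\]
Take $w=1$ in the linear case and the longest element in the Hermitian case. Then
$\cS_w$ counts rational Borel subalgebras, and direct summation gives
$C\sgn(w)=q^{\binom a2}$. Thus $C=(\pm q)^{\binom a2}$.

For nilpotent $Y$ only $t'=0$ contributes. The stalk there is
$H^*(\mathcal B_\lambda)$, a quotient of the cohomology of the flag variety
\cite{HS77}. Our Frobenius acts on it by $(\pm q)^i$ in degree $2i$. So
$\cS_w(Y,0)=Q_w^\lambda(\pm q)$.

The invariant part of the Grothendieck--Springer sheaf on $\mathfrak g$ is
constant, so $\frac1{a!}\sum_w\sum_t\cS_w(X,t)=1$. Summing the displayed identity
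over the $t\in\ft_w$ above $p$ and averaging over $w$ gives the result.
\end{proof}

\subsection{A local functional equation}

\begin{lemma}\label{lem:fe}
The function $Z(\phi,z)$ is rational, and \eqref{eq:fe} holds. On either side,
$c$ depends only on $q$, $n$ and $\sgn V$.
\end{lemma}

\begin{proof}
For $\fs$ this is \cite[Theorem 3.3]{GJ72} for the trivial representation. For
$\fs'$ it is well known in characteristic zero. We give a proof for all $F$.
Multiplication by a Gram matrix identifies $\fs'$ with the Hermitian matrices and
changes $c$ by a monomial. So we may assume that $V$ has an orthonormal basis.

Let $\phi_0$ be the indicator function of the integral matrices, and
$D_n(z)=Z(\phi_0,z)$. Hermitian lattices over $\cO_E$ have orthogonal bases.
Diagonalizing a coset of a lattice shows that $Z(\phi,z)$ is a combination of
$D_0,\dots,D_n$ with Laurent polynomial coefficients.

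Sort the integral matrices by their first row. Either $X_{11}$ is a unit; or it
is not, but the row is nonzero modulo $\pi$; or the row is zero modulo $\pi$ and
$\val X_{11}=1$; or the row is zero modulo $\pi$ and $\val X_{11}\ge2$. Schur
complements in the first three cases, and rescaling in the last, give
\[
(1-q^{-2n}z^2)D_n=(1-q^{-1})(1+q^{1-2n}z)D_{n-1}+q^{-1}(1-q^{2-2n})D_{n-2}.
\]
By induction, $D_n/D_{n-1}=(1+s)/(1+sz)$ with $s=(-q)^{-n}$. This proves
rationality.

The distributions $Z(\hat\phi,z)$ and $Z(\phi,\pm y)$ transform by the same
character of $\GL_n(E)$. There are two open orbits and finitely many others. The
stabilizer of a singular matrix contains an element whose determinant has
valuation one. So for generic $y$ the singular orbits support no such
distribution, and
\[
\frac{Z(\hat\phi,z)}{D_n(z)}
=c_+\frac{Z(\phi,y)}{D_n(y)}+c_-\frac{Z(\phi,-y)}{D_n(-y)} .
\]
Taking $\phi=\phi_0$ gives $c_++c_-=1$.

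Now let $\phi$ be the indicator function of the matrices with
$X_{11}\in\pi^{-1}\cO$ and all other entries integral. Then $\hat\phi$ is $q$
times the indicator function of the integral matrices with $X_{11}\in\pi\cO$.
Therefore
\[
\frac{Z(\phi,y)}{D_n(y)}=1+(q-1)\frac{s+y^{-1}}{1+s},\qquad
\frac{Z(\hat\phi,z)}{D_n(z)}=1+(q-1)\frac{s-sz}{1+s}.
\]
Since $y^{-1}=-sz$, we get $c_-=0$ and $c(z)=D_n(z)/D_n(y)$.
\end{proof}

\subsection{Witt's theorem for lattice chains}

\begin{lemma}\label{lem:witt}
Let $M\supsetneq M^+$ be consecutive members of a self-dual periodic chain $\cL$
with stabilizer $P$. Any two vectors of norm one in $M\smallsetminus M^+$ are
conjugate under $P$.
\end{lemma}

\begin{proof}
A point in the facet of $P$ is a self-dual additive norm $d$ on $V$ whose balls
are the members of $\cL$. Thus $\val(x,y)\ge d(x)+d(y)$, and for each $x\neq0$
equality holds for some $y\ne0$. A unitary operator lies in $P$ if it does not
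decrease $d$. Let $v,v'$ be the two vectors. Then $d(v)=d(v')=\rho\le0$.

Suppose first that $t=(v,v-\xi v')$ has valuation $2\rho$ for some $\xi\in E^1$.
Put $w=v-\xi v'$. The map $x\mapsto x-t^{-1}(x,w)w$ is unitary, lies in $P$, and
sends $v$ to $\xi v'$. Since $E^1\subset P$, we are done. This covers the case
$\rho=0$, because $E^1$ has more than one residue class. It also covers the case
$\val(v,v')=2\rho<0$.

It remains to treat $\rho<0$ and $\val(v,v')>2\rho$. A vector space is not a
union of two proper subspaces. So there is $y$ with $d(y)\ge-\rho$, $(v,y)=1$ and
$(v',y)$ a unit. Choose $c$ with $\val c\ge-2\rho$ and $\Nm(1+c)=1-(y,y)$. Then
$y+cv$ is isotropic and still pairs to units with $v$ and $v'$. After rescaling,
we may thus assume that $y$ is isotropic.

Put $t=(v',y)$ and $y_1=v+c'y$, where $c'\in\cO_E$ has trace $-1$. Then $(y_1,y)$
is a hyperbolic pair. The map $y_1\mapsto ty_1$, $y\mapsto\bar t^{-1}y$, extended
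by the identity on the orthogonal complement, lies in $P$. Applying it to $v$ and
rescaling $y$, we arrange that $(v,y)=(v',y)=1$. With $w=v'-v$, the Eichler
transformation
\[
x\longmapsto x+(x,y)w-(x,w)y+(v,w)(x,y)y
\]
is unitary, lies in $P$, and sends $v$ to $v'$.
\end{proof}

\end{document}
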